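\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,tikz,hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ext}{ext}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{intheorem}{Theorem}

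\title{A resolution of singularities that is functorial for families of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
In characteristic zero, resolution of singularities can be made functorial for smooth morphisms but not for all morphisms, and Koll\'ar (\cite{kollar}) suggested that smooth morphisms are as far as one can go. We construct a strong resolution that is functorial for all flat morphisms with reduced fibres: every such morphism lifts to the resolutions, and for a smooth morphism the lift is a base change. The reason this is possible is that, although a variety is the total space of infinitely many families, they impose only finitely many conditions on its resolution. A variant of our functor moreover preserves products. We also show that a resolution functor preserving products can never give normal crossings divisors for all varieties. One section illustrates the main definitions on toric varieties.
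\end{abstract}

\section{Introduction}
Resolution of singularities (\cite{hironaka}) is often applied to several varieties at once, with maps between them. Let $f: X \to Y$ be a dominant morphism of irreducible varieties over a field $k$ of characteristic zero. It is easy to find resolutions to which $f$ lifts, by resolving $Y$ first and adapting the resolution of $X$ to $f$. The problem of functoriality is to choose the resolution of each variety once and for all, in such a way that as many morphisms as possible lift. We phrase it as follows.

\begin{definition}[cf.\ \cite{kollar}, paragraphs 3 and 4]
\label{def:functor}
Let $\mathcal{C}$ be a class of morphisms of varieties containing the smooth morphisms. A \emph{resolution functor for $\mathcal{C}$} assigns to every variety $X$ a projective birational morphism $R(X) \to X$ from a smooth variety, which is an isomorphism over the smooth locus of $X$, such that
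\begin{enumerate}
\item every $f: X \to Y$ in $\mathcal{C}$ lifts to a morphism $R(f): R(X) \to R(Y)$;
\item if $f$ is smooth, then $R(X) = X \times_Y R(Y)$.
\end{enumerate}
It is \emph{strong} if the preimage of $\Sing X$ is always a simple normal crossings divisor.
\end{definition}

Strong resolution functors for the class of smooth morphisms are constructed in \cite{villamayor,bm97,wlodarczyk,kollar}. Koll\'ar shows in \cite[Example~3.4]{kollar} that there is none for the class of all morphisms, and suggests that smooth morphisms are the best one can hope for. Functoriality has since been extended to regular morphisms of schemes (\cite{bmt,temkin12,temkin18}), but a regular morphism of $k$-varieties is smooth. Abramovich, Temkin and W{\l}odarczyk obtain functoriality for log smooth morphisms in \cite{atwlog}; there the input carries a log structure and the output is a toroidal orbifold. Their relative theory \cite{atwrel} treats much more general morphisms, by modifications of the source and target that depend on the morphism.

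We show that one can go well beyond smooth morphisms without changing anything else in Definition~\ref{def:functor}. By a \emph{family} we mean a flat morphism of varieties with reduced fibres. There is no properness assumption, and no further restriction on the singularities of the source, the target or the fibres. Examples are projections from products, families of nodal curves, and flat families of normal varieties.

\begin{intheorem}[Theorem~\ref{thm:families}]
\label{thm:A}
There is a strong resolution functor for the class of all families. It commutes with extension of the ground field.
\end{intheorem}

The lift of a family is unique, so lifts compose. Hence every diagram of varieties and families, finite or infinite, is resolved simultaneously. The same theorem holds for log resolutions of pairs.

The following example shows what a resolution has to do in order for families to lift.

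\begin{example}
\label{ex:intro}
Let $Q$ be the cone $uv = w^2$, and let $X$ be the threefold $x_1x_2x_3 = w^2$, which is singular along the three $x_i$-axes. The map
\[
f_3: X \to Q, \qquad (x_1,x_2,x_3,w) \mapsto (x_1x_2,x_3,w)
\]
is a family of nodal curves, whose fibre over the vertex consists of the first two axes. Permuting the $x_i$ gives families $f_1$ and $f_2$.

The variety $X$ is toric. Its cone is $\R_{\geq 0}^3$, with the coordinate $a_i$ recording the order of $x_i$. Every resolution of $Q$ dominates the blowup of the vertex, and this blowup pulls back along $f_3$ to the subdivision by the plane $a_1 + a_2 = a_3$. So $R(X)$ has to dominate the subdivision in the middle of Figure~\ref{fig:triangle}. The subdivision on the right is also a resolution of $X$, but $f_3$ does not lift to it.

Each of the three planes can be recovered without knowing the family. It describes the modification which extracts the exceptional divisors over two of the three axes, and no other divisor.
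\end{example}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[thick,scale=0.8]
\foreach \s in {0,5.5,11} {\draw (\s,0) -- (\s+4,0) -- (\s+2,3.4) -- cycle;}
\draw (1,1.7) -- (3,1.7);
\draw (6.5,1.7) -- (8.5,1.7) -- (7.5,0) -- cycle;
\draw (12,1.7) -- (13,0) -- (14,1.7);
\draw (13,0) -- (13,3.4);
\end{tikzpicture}
\caption{Cross-sections of three subdivisions of $\R_{\geq 0}^3$, with the $a_3$-axis at the top.}
\label{fig:triangle}
\end{figure}

The last observation holds in general. A family is smooth at the generic points of its fibres, and it follows that $X \times_Y R(Y)$ is determined, up to normalisation, by a subset of the exceptional divisors of $R(X)$. We call a modification obtained from such a subset a \emph{part} of the resolution. There are only finitely many parts, and we construct a resolution that \'etale locally dominates all of its own parts.

The construction extracts a divisor over a point only when it has to. Because of this, a variant of it also preserves products.

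\begin{intheorem}[Theorem~\ref{thm:families}, Theorem~\ref{thm:products}]
\label{thm:B}
There is a resolution functor $R^\times$ for the class of all families such that $R^\times(X \times Y) = R^\times(X) \times R^\times(Y)$ for all varieties $X$ and $Y$.
\end{intheorem}

Koll\'ar observed in \cite[4.4]{kollar} that products conflict with simple normal crossings. Allowing the divisor to cross itself does not help.

\begin{intheorem}[Theorem~\ref{thm:nonc}]
\label{thm:C}
For every resolution functor for smooth morphisms that preserves products, there is a normal fivefold $X$ for which the preimage of $\Sing X$ is not a normal crossings divisor.
\end{intheorem}

We do not settle whether a resolution functor exists for \emph{all} flat morphisms; see Remark~\ref{rem:flat}. We also do not claim that our resolutions are sequences of blowups in smooth centres.

\section{Conventions and notation}
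Throughout, $k$ is a field of characteristic zero. A \emph{variety} is a reduced separated $k$-scheme of finite type, not necessarily irreducible or equidimensional. All schemes are noetherian, quasi-excellent and defined over $\Q$. We write $X^\nu$ for the normalisation of $X$. For $x \in X$ we write $X_x = \Spec \Ocal_{X,x}$, and $X_{(x)}$ for the strict henselisation. Both are again quasi-excellent.

A \emph{modification} of a reduced scheme $X$ is a proper morphism $W \to X$, with $W$ reduced, that is an isomorphism over a dense open subset with dense preimage. There is at most one $X$-morphism from a modification $W'$ to a modification $W$. If there is one, we say that $W'$ \emph{dominates} $W$. We identify isomorphic modifications.

A morphism is \emph{regular} if it is flat with geometrically regular fibres. Smooth morphisms, extensions of the ground field, and the maps $X_{(x)} \to X_x \to X$ are regular. Regular morphisms are stable under composition and under base change of finite type. If $g: T \to X$ is regular, then $T$ is reduced, normal or regular at $t$ if and only if $X$ is so at $g(t)$. See \cite[\S 32]{matsumura}.

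An irreducible closed subset $C \subset X$ through $x$ is \emph{unibranch} at $x$ if its preimage in $X_{(x)}$ is irreducible. Equivalently, $C^\nu$ has exactly one geometric point over $x$ (\cite[IV, 18.8.15]{ega}). Given finitely many closed subsets of $X$, we can pass to an \'etale neighbourhood of $x$ on which every irreducible component of each of them passes through $x$ and is unibranch there.

\begin{lemma}
\label{lem:irreducible}
Let $g: T \to X$ be regular and let $x = g(t)$. Then $T_{(t)} \to X_{(x)}$ is regular and surjective, and the preimage of every irreducible closed subset $C \subset X_{(x)}$ is irreducible.
\end{lemma}
\begin{proof}
The map is flat and local, hence surjective. Its fibres are open in the fibres of $T_{(t)} \to X$. So they are regular, and hence geometrically regular as the characteristic is zero. The scheme $C^\nu$ is connected and finite over $X_{(x)}$, so it is local with the same algebraically closed residue field. Then $C^\nu \times_{X_{(x)}} T_{(t)}$ is local and normal, hence irreducible, and it surjects onto the preimage of $C$.
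\end{proof}

\subsection{Resolution for regular morphisms}
A finite ordered tuple $B = (B_1,\dots,B_n)$ of effective divisors on a regular scheme is \emph{snc} if every scheme-theoretic intersection of $j$ of its members is empty or regular of pure codimension $j$. We write $|B|$ for the union of the supports. The following theorem of Temkin is the only result on resolution that we use.

\begin{theorem}[{\cite[Theorem~1.2.1]{temkin12}, \cite[Theorem~1.1.3]{temkin18}}]
\label{thm:temkin}
\leavevmode
\begin{enumerate}
\item To every reduced scheme $X$ one can assign a sequence of blowups $\Fcal(X) \to X$, with centres lying over $\Sing X$, such that $\Fcal(X)$ is regular.
\item To every regular scheme $X$ with a tuple $B = (B_1,\dots,B_n)$ of effective divisors one can assign a sequence of blowups $X' \to X$ in regular centres, lying over the locus where $B$ is not snc, such that the complete transform $B'$ of $B$ is snc.
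\end{enumerate}
Both sequences commute with base change along surjective regular morphisms.
\end{theorem}

Here blowups in the empty subscheme are always omitted. Of the complete transform we only need the following. It is a tuple $(B'_1,\dots,B'_{n'})$ with $n' \geq n$, whose formation commutes with these base changes. Its support is the preimage of $|B|$. Over the locus where $B$ is snc, we have $B'_i = B_i$ for $i \leq n$ and the other members are empty.

\section{A toric picture}
This section describes our main notions for toric varieties, where they can be drawn. It is not used in the proofs.

Let $X$ be the affine toric variety of a cone $\sigma$. A nonzero monomial ideal gives a concave piecewise linear function $\varphi \geq 0$ on $\sigma$. The normalised blowup of the ideal is the subdivision into the domains of linearity of $\varphi$, and the values of $\varphi$ on the rays give a divisor whose negative is relatively ample. A modification with such a divisor will be called a \emph{model}.

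Let $\Delta$ be a union of faces of $\sigma$, corresponding to an open subset of $X$. Put
\[
\varphi_\Delta = \min\{\chi \in \sigma^\vee \mid \chi \geq \varphi \text{ on } \Delta\}.
\]
This function agrees with $\varphi$ on $\Delta$, and every ray of its subdivision on which it is positive lies in $\Delta$. The models $\varphi_\Delta$ are the \emph{parts} of $\varphi$. The condition we will impose is that the subdivision of $\varphi$ refines that of every $\varphi_\Delta$.

\begin{example}
In Example~\ref{ex:intro}, the ideal of the singular locus gives
\[
\varphi = \min\left(a_1+a_2,\ a_1+a_3,\ a_2+a_3,\ \tfrac12(a_1+a_2+a_3)\right),
\]
whose subdivision is in the middle of Figure~\ref{fig:triangle}. If $\Delta$ is the union of the facets $a_1 = 0$ and $a_2 = 0$, then $\varphi_\Delta = \min(a_1+a_2,a_3)$. This is the function of the pullback along $f_3$ of the ideal of the vertex of $Q$.
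\end{example}

Subdividing the interior of $\sigma$ does not change $\varphi_\Delta$ when $\Delta$ lies in the boundary. So the condition can be achieved by induction on the dimension of the faces. For general varieties we use the same induction on the dimension of the local rings. The main difference is that a set of divisors need not define a part at all, since the corresponding Rees algebra need not be finitely generated.

\section{Models and their parts}
\label{sec:models}
In this section $X$ is a normal scheme. We define models and their parts, and study how they behave under regular morphisms.

\begin{definition}
A \emph{model} of $X$ is a pair $M = (W,F)$, where $q: W \to X$ is a modification with $W$ normal, and $F$ is an effective $\Q$-Cartier $\Q$-divisor such that $-F$ is $q$-ample. The \emph{centres} of $M$ are the images in $X$ of the generic points of the components of $F$. We write $M_x$ for the restriction of $M$ to $X_x$.
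\end{definition}

When $mF$ is Cartier, we have an ideal $I_m(M) = q_*\Ocal_W(-mF) \subset \Ocal_X$. By ampleness, for all sufficiently divisible $m$ we have
\[
W = \Bl_{I_m(M)} X \quad\text{and}\quad I_m(M)\Ocal_W = \Ocal_W(-mF).
\]
In that case we say that $m$ \emph{presents} $M$. A modification $X'$ then dominates $W$ if and only if $I_m(M)\Ocal_{X'}$ is invertible. So domination can be checked after a surjective regular base change, and the set of $x$ such that it holds over $X_x$ is open. One model dominates another if its modification does.

The first statement below is a form of the principle of Matsusaka and Mumford (\cite{mm}) that a polarised model is determined in codimension one.

\begin{lemma}
\label{lem:models}
\leavevmode
\begin{enumerate}
\item Let $M$ and $N$ be models of $X$ with $M_c = N_c$ whenever $c$ is a centre of $M$ or of $N$. Then $M = N$.
\item Let $g: T \to X$ be regular. Then the base change $g^*M$ is a model of $T$, with $I_m(g^*M) = I_m(M)\Ocal_T$. Its centres are the generic points of the fibres of $g$ over the centres of $M$.
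\item Every model of $X_x$ extends to a model of an open neighbourhood of $x$ with the same centres.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $F = \sum a_P P$. A function $h$ on an open subset of $X$ is a section of $I_m(M)$ if and only if
\begin{equation}
\label{eq:valuations}
\ord_P(h) \geq m a_P \quad\text{for every $P$ whose centre lies in that open subset.}
\end{equation}
In (1), the two models have the same valuations $\ord_P$ with the same coefficients. So $I_m(M) = I_m(N)$ for an $m$ presenting both, and $M = N$.

In (2), the scheme $W \times_X T$ is normal because $g$ is regular, and the statement on ideals is flat base change. Let $P$ have centre $c$. By flatness the generic points of $P \times_X T$ are those of $\Spec k(P) \times_{\Spec k(c)} g^{-1}(c)$. This scheme is faithfully flat over $g^{-1}(c)$, so they map onto the generic points of $g^{-1}(c)$.

For (3), choose an $m$ presenting the model, extend $I_m$ to a neighbourhood of $x$, and blow it up. The non-normal locus of the blowup has closed image not containing $x$, and we remove this image. A new centre does not specialise to $x$, so we can remove its closure as well.
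\end{proof}

\begin{definition}
\label{def:part}
Let $M$ be a model of an open subset $U \subset X$. A \emph{part} of $M$ over $X$ is a model $N$ of $X$ such that every centre $c$ of $N$ lies in $U$ and satisfies $N_c = M_c$. When $U = X$ we just call $N$ a part of $M$.
\end{definition}

The centres of a part form a subset of the centres of $M$, and by Lemma~\ref{lem:models}(1) this subset determines the part. In particular \emph{there are only finitely many parts}. By Lemma~\ref{lem:models}(2), parts pull back to parts along regular morphisms. They also descend.

\begin{lemma}
\label{lem:descent}
Let $M$ be a model of an open subset $U \subset X$, let $\Sigma$ be a set of centres of $M$, and let $g: T \to X$ be regular and surjective. Let $N$ be a part of $g^*M$ over $T$, whose centres are exactly the centres of $g^*M$ lying over $\Sigma$. Then $N$ is the pullback of a part of $M$ over $X$ with set of centres $\Sigma$.
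\end{lemma}
\begin{proof}
Suppose a centre $c'$ of $M$ specialises to $c \in \Sigma$, and let $d$ be a centre of $N$ over $c$. By going down, some generic point $d'$ of $g^{-1}(c')$ specialises to $d$. Then $d'$ is a centre of $(g^*M)_d = N_d$, so $c' \in \Sigma$. Hence the open set $V$, obtained from $U$ by removing the closures of the centres not in $\Sigma$, contains $\Sigma$. By Lemma~\ref{lem:models}(1) we have $N = g^*M$ over $g^{-1}(V)$.

Let $m$ present both $M$ and $N$, and let $j: V \to X$ be the inclusion. The largest ideal of $\Ocal_X$ extending $I_m(M)|_V$ is
\[
J = \ker\big(\Ocal_X \to j_*(\Ocal_V/I_m(M)|_V)\big),
\]
and its formation commutes with flat base change. All centres of $N$ lie in $g^{-1}(V)$, so by \eqref{eq:valuations} the ideal $I_m(N)$ is the largest extension of its restriction to $g^{-1}(V)$. Therefore $I_m(N) = J\Ocal_T$. So $\Bl_J X$, with $1/m$ times the divisor cut out by $J$, pulls back to $N$. It is normal because its pullback is. Its set of centres is $\Sigma$ by Lemma~\ref{lem:models}(2), and it agrees with $M$ over $V$.
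\end{proof}

\begin{corollary}
\label{cor:henselian}
Let $h: T_{(t)} \to X_{(x)}$ be as in Lemma~\ref{lem:irreducible}, and let $M$ be a model of an open subset of $X_{(x)}$. Then pullback is a bijection from the parts of $M$ over $X_{(x)}$ to the parts of $h^*M$ over $T_{(t)}$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:irreducible} there is exactly one centre of $h^*M$ over each centre of $M$. So Lemma~\ref{lem:descent} applies to every part.
\end{proof}

We can now state the condition that will make families lift.

\begin{definition}
A model $M$ of $X$ is \emph{saturated at $x$} if its pullback to $X_{(x)}$ dominates all parts of that pullback. It is \emph{saturated} if this holds at every point.
\end{definition}

\begin{proposition}
\label{prop:saturated}
Let $M$ be a model of $X$.
\begin{enumerate}
\item If $g: T \to X$ is regular, then $g^*M$ is saturated at $t$ if and only if $M$ is saturated at $g(t)$.
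\item If $M$ is saturated, then it dominates all of its parts.
\item The set of points at which $M$ is saturated is constructible.
\end{enumerate}
\end{proposition}
\begin{proof}
Statement (1) follows from Corollary~\ref{cor:henselian}, since domination can be checked after a surjective regular base change. For (2), a part of $M$ pulls back to a part over every $X_{(x)}$, where it is dominated. Statement (3) is proved in Appendix~\ref{sec:appendix}.
\end{proof}

\section{The distinguished model of a pair}
\label{sec:construction}
A \emph{pair} $(X,Z)$ consists of a reduced scheme $X$ and a nowhere dense closed subset $Z$ containing $\Sing X$. In this section $X$ is normal, and we construct our resolutions of $(X,Z)$. We treat two cases at the same time: the \emph{strong case} leads to Theorem~\ref{thm:A}, and the \emph{plain case} to Theorem~\ref{thm:B}.

For a $\Q$-divisor $E$ and $a > 0$, let $E^{(a)}$ be the reduced sum of the components of $E$ that have coefficient $a$.

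\begin{definition}
\label{def:good}
A model $(X',E)$ of $X$ is a \emph{good} model of $(X,Z)$ if
\begin{enumerate}
\item $X'$ is regular and $\Supp E$ is the preimage of $Z$;
\item it is saturated;
\item in the strong case, the nonzero divisors $E^{(a)}$ form an snc tuple.
\end{enumerate}
\end{definition}

Over $X \setminus Z$ we have $E = 0$, so there $X' \to X$ is finite, and hence an isomorphism. Goodness is preserved by regular pullback and descends along surjective regular morphisms. For (2) this is Proposition~\ref{prop:saturated}(1). For (3) we use that reduced divisors pull back to reduced divisors, so that the formation of $E^{(a)}$ commutes with pullback.

\begin{theorem}
\label{thm:distinguished}
In both cases, one can assign to every normal pair $(X,Z)$ a good model $D(X,Z)$ with the following properties.
\begin{enumerate}
\item If $g: T \to X$ is regular, then $D(T,g^{-1}(Z)) = g^*D(X,Z)$.
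\item If $M$ is a good model of $(X,Z)$ with $M_c = D(X,Z)_c$ for every centre $c$ of $M$, then $M = D(X,Z)$.
\end{enumerate}
\end{theorem}

As in \cite{temkin08}, we use noetherian induction, and localise at a generic point of the locus that has not been treated yet. For this we need to spread out a good model from a local scheme, and to extend a good model over the closed point of a local scheme.

\begin{lemma}
\label{lem:spread}
Every good model over $X_x$ extends to a good model over an open neighbourhood of $x$ with the same centres.
\end{lemma}
\begin{proof}
Extend it by Lemma~\ref{lem:models}(3). The regular locus of $X'$ and the locus where a tuple is snc are open, and $X' \to X$ is proper. Two closed subsets of $X'$ that agree over $X_x$ agree over a neighbourhood of $x$. So conditions (1) and (3) hold near $x$. The saturated locus is constructible and contains every generisation of $x$, so it is a neighbourhood of $x$.
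\end{proof}

\subsection{Extending over a point}
Let $(S,Z)$ be a normal pair with $S$ local, whose closed point $s$ lies in $Z$. Let $\m$ be the maximal ideal and put $U = S \setminus \{s\}$. We call a regular morphism $T \to S$ from a local scheme \emph{tight} if the preimage of $s$ consists of the closed point of $T$. A tight morphism is surjective, and $\m\Ocal_T$ is the maximal ideal of $T$.

\begin{proposition}
\label{prop:ext}
To every such $(S,Z)$ and every good model $M$ of $(U,Z \cap U)$ one can assign a good model $\ext(M)$ of $(S,Z)$ extending $M$, such that
\begin{enumerate}
\item $\ext$ commutes with pullback along tight morphisms;
\item if $M$ has a good extension of which $s$ is not a centre, then $\ext(M)$ is that extension.
\end{enumerate}
\end{proposition}
\begin{proof}
An extension as in (2) is unique by Lemma~\ref{lem:models}(1), and if it exists we define $\ext(M)$ to be it. Its pullback along a tight morphism $g$ is again such an extension. Conversely, suppose $g^*M$ has such an extension. This is a part of $g^*M$ having all of its centres, so it descends by Lemma~\ref{lem:descent}, and the descended model is a good extension of $M$. So this case is compatible with tight morphisms.

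For all other $M$ we construct a good extension in four steps. Each step commutes with tight pullback.

\emph{Step 1: a regular extension.} Let $m$ be the least positive integer presenting $M$, and let $J$ be the largest ideal of $\Ocal_S$ extending $I_m(M)$. Put $X_1 = \Bl_{\m J} S$, and let $E_1$ be $1/m$ times the Cartier divisor cut out by $\m J$. Then $(X_1,E_1)$ restricts to $M$ over $U$, the divisor $-E_1$ is ample, and $\Supp E_1$ is the preimage of $Z$. Put $X_2 = \Fcal(X_1)$. As $X_1$ is regular over $U$, this only changes the closed fibre. The integer $m$ and the ideals $\m$ and $J$ are compatible with tight pullback, hence so is this step.

\emph{Step 2: dominating the parts.} We denote base change to $\tilde S = S_{(s)}$ by a tilde. Let $N_1,\dots,N_r$ be the parts of $\tilde M$ over $\tilde S$, let $n$ be the least positive integer presenting all of them, and put
\[
K = \prod_{i=1}^r I_n(N_i).
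\]
(A similar product, with factors indexed by the cuts of a dual graph, is blown up in \cite[Section~6]{spelier}.) Since $\tilde X_2$ is regular, there is a unique factorisation $K\Ocal_{\tilde X_2} = \Ocal(-A)\cdot \tilde L$, where $A$ is an effective divisor and the ideal $\tilde L$ vanishes in codimension at least two.

Over $\tilde U$, each $N_i$ is a part of the saturated model $\tilde M$. So by Proposition~\ref{prop:saturated}(2) the ideal $K\Ocal_{\tilde X_2}$ is invertible over $\tilde U$. Hence $\tilde L$ contains $\m^e\Ocal_{\tilde X_2}$ for some $e$. The absolute Galois group of $k(s)$ acts on $\tilde S$ over $S$ and permutes the $N_i$, so it preserves $K$ and $\tilde L$. The ring $\Ocal_{\tilde S}/\m^e\Ocal_{\tilde S}$ is the union of the finite \'etale Galois extensions of $\Ocal_S/\m^e$. By Galois descent, $\tilde L$ is therefore the pullback of a unique ideal $L \subset \Ocal_{X_2}$, and $L$ contains $\m^e\Ocal_{X_2}$.

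Put $X_3 = \Fcal(\Bl_L X_2)$. This again only changes the closed fibre. The ideal $K$ becomes invertible on $\tilde X_3$, hence so does each of its factors. So $\tilde X_3$ dominates every $N_i$. By Corollary~\ref{cor:henselian}, the set $\{N_1,\dots,N_r\}$ is compatible with tight pullback. Then so are $n$, $K$, $\tilde L$, $L$ and $X_3$.

\emph{Step 3: normal crossings.} In the plain case put $X_4 = X_3$. In the strong case write $M = (W,F)$. Let $B$ be the tuple on $X_3$ consisting of the closures of the nonzero $F^{(a)}$ in increasing order of $a$, followed by the reduced closed fibre. The latter is a divisor because $\m\Ocal_{X_1}$ is invertible. The tuple $B$ is snc over $U$. So Theorem~\ref{thm:temkin}(2) gives $X_4 \to X_3$, an isomorphism over $U$, with an snc tuple $B'$ whose support is the preimage of $Z$. Let $H_j$ be the sum of the components of $B'_j$ that lie over $s$. In the plain case there are no $H_j$.

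\emph{Step 4: the divisor.} The map $X_4 \to X_1$ is a sequence of blowups with centres over $s$. Let $G_1,\dots,G_l$ be the pullbacks to $X_4$ of their exceptional Cartier divisors, in order. Writing $E_1$ also for its pullback, consider
\[
E = E_1 + \sum_i \varepsilon_i G_i + \sum_j \eta_j H_j, \qquad \varepsilon_i,\eta_j \in \Q_{>0}.
\]
Its support is the preimage of $Z$. If $1 \gg \varepsilon_1 \gg \dots \gg \varepsilon_l$ and the $\eta_j$ are small enough, then $-E$ is ample.

In the strong case, every component of $E$ lies in exactly one member of $B'$. Components meeting the preimage of $U$ keep their coefficients from $F$, so two of them with equal coefficients lie in the same member. Every other component lies in one $H_j$, and its coefficient is $\eta_j$ plus a number independent of $\eta$. So for $\eta$ outside finitely many affine hyperplanes, each $E^{(a)}$ is a union of connected components of a single $B'_j$. Then the $E^{(a)}$ form an snc tuple.

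Fix once and for all an enumeration of the finite tuples of positive rational numbers. Take the first tuple $(\varepsilon,\eta)$ for which $-E$ is ample and, in the strong case, the $E^{(a)}$ form an snc tuple. These conditions hold if and only if they hold after a tight pullback, so the choice is compatible with tight pullback. Put $\ext(M) = (X_4,E)$.

It remains to see that $\ext(M)$ is saturated. At the points of $U$ this holds because $M$ is saturated. Consider a part of the pullback of $\ext(M)$ to $\tilde S$. If the closed point is one of its centres, then it is that pullback itself. Otherwise it is one of the $N_i$, and it is dominated by Step~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distinguished}]
For a good model $M$ of $(X,Z)$ and $x \in Z$, let $M_x^\circ$ be the restriction of $M$ to $X_x \setminus \{x\}$. Call $M$ \emph{distinguished} if
\begin{equation}
\label{eq:distinguished}
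M_x = \ext(M_x^\circ)
\end{equation}
for every centre $x$ of $M$. If $x \in Z$ is not a centre, then \eqref{eq:distinguished} holds automatically by Proposition~\ref{prop:ext}(2). So a distinguished model satisfies \eqref{eq:distinguished} at all points of $Z$.

There is at most one distinguished model. Indeed, let $M$ and $N$ be distinguished. We show $M_x = N_x$ by induction on $\dim X_x$. For $x \notin Z$ both are trivial. For $x \in Z$, the induction hypothesis and Lemma~\ref{lem:models}(1) give $M_x^\circ = N_x^\circ$, and we apply \eqref{eq:distinguished}. Then $M = N$ by Lemma~\ref{lem:models}(1).

The pullback of a distinguished model $M$ along a regular morphism $g: T \to X$ is distinguished. It is good, and each of its centres $t$ is a generic point of the fibre over a centre $x$ of $M$. So $T_t \to X_x$ is tight, and \eqref{eq:distinguished} at $t$ follows from Proposition~\ref{prop:ext}(1).

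By these two facts, distinguished models of open subsets of $X$ glue. So there is a largest open subset $X_0 \subset X$ that has a distinguished model, and it contains $X \setminus Z$. Suppose $X_0 \neq X$, and let $x$ be a generic point of the complement. Then $X_x \setminus \{x\}$ maps to $X_0$, so it has a distinguished model $M$. By Lemma~\ref{lem:spread}, we can extend $\ext(M)$ to a good model of a neighbourhood of $x$ without adding centres. This model satisfies \eqref{eq:distinguished} at $x$ by construction, and at its other centres because $M$ is distinguished. So $x \in X_0$, a contradiction.

We let $D(X,Z)$ be the distinguished model. We have proved (1). A model $M$ as in (2) satisfies \eqref{eq:distinguished} at its centres because $D(X,Z)$ does, so (2) follows from uniqueness.
\end{proof}

\section{Lifting families}
We now return to varieties. For a pair $(X,Z)$ with $X$ a variety, let $Z^\nu$ be the preimage of $Z$ in $X^\nu$. We write $R(X,Z)$ for the variety underlying $D(X^\nu,Z^\nu)$ in the strong case, and $R^\times(X,Z)$ in the plain case. When $Z = \Sing X$ we omit it from the notation.

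\begin{definition}
\label{def:family}
A \emph{family of pairs} $(X,Z_X) \to (Y,Z_Y)$ is a family $f: X \to Y$ for which there is an open subset $V \subset X$, dense in every fibre, such that $f|_V$ is smooth and $Z_X \cap V = f^{-1}(Z_Y) \cap V$.
\end{definition}

Every family is a family of pairs $(X,\Sing X) \to (Y,\Sing Y)$. Indeed, reduced fibres are generically smooth in characteristic zero, so we can take $V$ to be the smooth locus of $f$. Hence the following theorem implies Theorem~\ref{thm:A}.

\begin{theorem}
\label{thm:families}
The variety $R(X,Z)$ is smooth. The map $R(X,Z) \to X$ is projective and an isomorphism over $X \setminus Z$, and the preimage of $Z$ is a simple normal crossings divisor. Its formation commutes with smooth base change and with extension of $k$. Every family of pairs $f: (X,Z_X) \to (Y,Z_Y)$ lifts uniquely to a morphism $R(X,Z_X) \to R(Y,Z_Y)$.

The same holds for $R^\times$, apart from the statement on normal crossings.
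\end{theorem}
\begin{proof}
Normalisation is finite and commutes with regular base change. So everything except the lifting follows from Definition~\ref{def:good} and Theorem~\ref{thm:distinguished}(1). A lift is unique because $f^{-1}(Y \setminus Z_Y)$ is dense, by flatness.

Write $M = D(X^\nu,Z_X^\nu)$ and $(Y',E) = D(Y^\nu,Z_Y^\nu)$. Put $W_0 = X \times_Y Y'$. It is flat over $Y'$ with reduced fibres, so it is reduced, and by flatness it is a modification of $X$. Let $W$ be its normalisation and let $F$ be the pullback of $E$ to $W$. The divisor $-E$ is ample over $Y$, and $W \to W_0$ is finite. So $-F$ is ample over $X$, and $(W,F)$ is a model of $X^\nu$. We will show that it is a part of $M$.

Let $V$ be as in Definition~\ref{def:family}. Over $V^\nu = V \times_Y Y^\nu$, the model $(W,F)$ is the pullback of $(Y',E)$ along a smooth morphism. By Theorem~\ref{thm:distinguished}(1) it agrees with $M$ there. So it is enough to show that all centres of $(W,F)$ lie over $V$.

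Let $w \in W_0$ and $y \in Y'$ be the images of the generic point of a component of $F$. As $W \to W_0$ is the normalisation of a variety, $w$ has codimension one in some irreducible component of $W_0$. Hence $\depth \Ocal_{W_0,w} \leq 1$, by \cite[Theorem~17.2]{matsumura}. Let $\Phi$ be the fibre of $W_0 \to Y'$ over $y$. By flatness (\cite[Theorem~23.3]{matsumura}) we have
\[
\depth \Ocal_{W_0,w} = \depth \Ocal_{Y',y} + \depth \Ocal_{\Phi,w}.
\]
The ring $\Ocal_{Y',y}$ is regular, and it has positive dimension because $y \in \Supp E$. So $\depth \Ocal_{\Phi,w} = 0$. Since $\Phi$ is reduced, $w$ is a generic point of $\Phi$. Now $\Phi$ is obtained from a fibre of $f$ by a field extension. So the image of $w$ in $X$ is a generic point of that fibre, and therefore lies in $V$.

So $(W,F)$ is a part of $M$, and $M$ dominates it by Proposition~\ref{prop:saturated}(2). Composing with $W \to Y'$ gives the lift.
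\end{proof}

\begin{remark}
If $X$ is normal, then the existence of $V$ alone is enough for $f$ to lift, even if $f$ is not flat. To see this, take $X$ irreducible and replace $Y$ by the open subset $f(X) = f(V)$. The preimage of $V$ is dense in every fibre of $W_0 \to Y'$. So the reduction of $W_0$ is a modification of $X$, and these fibres have pure dimension $\dim X - \dim Y$. The points of $W_0$ lying over $\Supp E$ but not over $V$ then form a set of dimension at most $\dim X - 2$. This set cannot contain $w$, and the rest of the proof is unchanged.
\end{remark}

\section{Products}
In this section we work in the plain case, and finish the proof of Theorem~\ref{thm:B}. For pairs of varieties $(X,Z_X)$ and $(Y,Z_Y)$, put $Z = (Z_X \times Y) \cup (X \times Z_Y)$. If $Z_X$ and $Z_Y$ are the singular loci, then $Z = \Sing(X \times Y)$.

\begin{theorem}
\label{thm:products}
We have $R^\times(X \times Y,Z) = R^\times(X,Z_X) \times R^\times(Y,Z_Y)$.
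\end{theorem}

A product of normal varieties is normal in characteristic zero, so we may assume that $X$ and $Y$ are normal. Models $M = (X',E)$ of $X$ and $N = (Y',F)$ of $Y$ then give a model
\[
M \times N = (X' \times Y',\ E \times Y' + X' \times F)
\]
of $X \times Y$. Its centres are the generic points of the sets $\overline{\{c\}} \times Y$ and $X \times \overline{\{d\}}$, where $c$ runs over the centres of $M$ and $d$ over those of $N$.

\begin{lemma}
\label{lem:product}
If $M$ and $N$ are saturated, then so is $M \times N$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:saturated}(1) we may assume that $k$ is algebraically closed. By Proposition~\ref{prop:saturated}(3) it is enough to treat a closed point $(x,y)$. After passing to \'etale neighbourhoods, we may assume that $X$ and $Y$ are irreducible, and that the closure of each centre passes through $x$, respectively $y$, and is unibranch there. Then the sets $\overline{\{c\}} \times Y$ and $X \times \overline{\{d\}}$ are irreducible and unibranch at $(x,y)$. So by Lemma~\ref{lem:descent}, every part over the strict henselisation at $(x,y)$ is the pullback of a part $P$ of $(M \times N)_{(x,y)}$. The centres of $P$ are indexed by a set $\Sigma_1$ of centres of $M$ and a set $\Sigma_2$ of centres of $N$.

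Let $\zeta$ be the generic point of $\{x\} \times Y$. The map $(X \times Y)_\zeta \to X_x$ is regular and surjective, and $(M \times N)_\zeta$ is the pullback of $M_x$. The centres of the part $P_\zeta$ are exactly those over $\Sigma_1$. By Lemma~\ref{lem:descent}, the model $M_x$ has a part with set of centres $\Sigma_1$. After shrinking $X$, Lemma~\ref{lem:models}(3) extends it to a part $M_1$ of $M$ with the same centres. In the same way we get a part $N_2$ of $N$ with set of centres $\Sigma_2$.

Now $M_1 \times N_2$ is a part of $M \times N$ with the same centres as $P$, so it restricts to $P$. As $M$ dominates $M_1$ and $N$ dominates $N_2$, the model $M \times N$ dominates it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
Take $M = D(X,Z_X)$ and $N = D(Y,Z_Y)$. By Lemma~\ref{lem:product}, the model $M \times N$ is a good model of $(X \times Y,Z)$. Each of its centres lies in $X \times (Y \setminus Z_Y)$ or in $(X \setminus Z_X) \times Y$. Over these open sets it is the pullback of $M$, respectively $N$, along a smooth projection. So it agrees there with $D(X \times Y,Z)$ by Theorem~\ref{thm:distinguished}(1), and we conclude by Theorem~\ref{thm:distinguished}(2).
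\end{proof}

\begin{corollary}
Let $f: X \to Y$ be locally trivial, meaning that $X$ has an \'etale cover by varieties that are \'etale over $Y \times \Phi$ for some variety $\Phi$, compatibly with the maps to $Y$. Then $R^\times(f)$ is smooth.
\end{corollary}
\begin{proof}
The map $f$ is a family. \'Etale locally on the source, its lift is the projection $R^\times(Y) \times R^\times(\Phi) \to R^\times(Y)$.
\end{proof}

\section{Comparison to work by Koll\'ar}
Two obstructions to functoriality are given in \cite{kollar}, and both use the cone $Q$ of Example~\ref{ex:intro}. Here we explain how they relate to our results.

The first is that the double cover $\A^2 \to Q$ does not lift to any resolution of $Q$. This map is not flat, so there is no conflict with Theorem~\ref{thm:A}.

The second is that an \'etale local procedure cannot tell apart the two components of the singular locus of $Q \times Q$. So a functor preserving products gives exceptional divisors that cross themselves on some varieties. Theorem~\ref{thm:B} shows that once the condition on the divisor is dropped, no obstruction remains. On the other hand, by letting the two components come together as the branches of a pinch point do, we can rule out even normal crossings. Recall that a divisor has \emph{normal crossings} if it has simple normal crossings \'etale locally. That normal crossings divisors need not extend over a boundary is also pointed out in \cite[\S 1.1]{temkin18}.

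\begin{theorem}
\label{thm:nonc}
Let $R'$ be a resolution functor for smooth morphisms that preserves products. Let $X$ be the quotient of $Q \times Q \times \A^1$ by the involution $\iota(a,b,z) = (b,a,-z)$. Then the reduced preimage $H \subset R'(X)$ of $\Sing X$ is not a normal crossings divisor.
\end{theorem}
\begin{proof}
Put $Q' = R'(Q)$, and let $C \subset Q'$ be the reduced preimage of the vertex, which is a curve. The function $t = z^2$ descends to $X$, and the quotient map is \'etale where $t \neq 0$. So over that locus we have
\[
R'(X) = (Q' \times Q' \times \G_m)/\iota, \qquad H = \big((C \times Q' \cup Q' \times C) \times \G_m\big)/\iota.
\]
Extend scalars to $\bar k$ and choose a smooth point $p \in C$. The rule $t \mapsto (p,p,\sqrt t)$ defines a morphism $\gamma: \G_m \to H$. Along $\gamma$ the divisor $H$ has two branches, which are exchanged by $\iota$. So the pullback of $H^\nu \to H$ along $\gamma$ is the double cover $z^2 = t$, which has no point over $\bar k((t))$.

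The composite $\G_m \to X$ extends over $t = 0$. By properness $\gamma$ extends as well, and gives an arc $\Spec \bar k[[t]] \to H$. Suppose $H$ has normal crossings. The arc lifts to an \'etale chart on which $H$ is a union of smooth divisors, and it lies in one of them. Hence it lifts to $H^\nu$, a contradiction.
\end{proof}

\begin{remark}
\label{rem:flat}
Neither obstruction rules out a resolution functor for all flat morphisms, and we do not know whether one exists. Our proof needs the generic points of the fibres to be reduced. For example, the pinch point $z^2v = w^2$ is a finite flat cover of $Q$ via $u = z^2$. The blowup of the vertex pulls back to a model with a centre over the origin, where the cover is not smooth. So this model is not forced to be a part.
\end{remark}

\appendix
\section{Constructibility of the saturated locus}
\label{sec:appendix}
Here we supply the one proof that was postponed in Section~\ref{sec:models}.

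\begin{proof}[Proof of Proposition~\ref{prop:saturated}(3)]
Let $\xi \in X$ have closure $C$. By \cite[$0_{\mathrm{III}}$, 9.2.3]{ega}, it is enough to find a nonempty open subset of $C$ on which $M$ is saturated either everywhere or nowhere. By Proposition~\ref{prop:saturated}(1), we may replace $X$ by an \'etale neighbourhood of $\xi$. So we may assume that the closure of every centre of $M$ passes through $\xi$ and is unibranch there. By Lemma~\ref{lem:models}(3), after shrinking $X$ the finitely many parts of $M_\xi$ extend to parts $N_1,\dots,N_r$ of $M$.

The normalisation of the closure of a centre is finite over $X$, so the number of geometric points in its fibres is constant on a nonempty open subset of $C$. Hence there is a nonempty open $C_0 \subset C$ at whose points all these closures are unibranch.

Let $x \in C_0$. Over each centre of $M$ there is exactly one centre of the pullback of $M$ to $X_{(x)}$. So by Lemma~\ref{lem:descent}, the parts of that pullback are the pullbacks of the parts of $M_x$. All centres specialise to $\xi$, so a part of $M_x$ restricts to a part of $M_\xi$ with the same centres. As parts are determined by their centres, the parts of $M_x$ are exactly $(N_1)_x,\dots,(N_r)_x$.

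So $M$ is saturated at $x \in C_0$ if and only if it dominates $N_1,\dots,N_r$ over $X_x$. This is an open condition on $x$. It therefore holds either on a nonempty open subset of $C_0$, or nowhere on $C_0$.
\end{proof}

\end{document}
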